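# One real can create Kurepa trees and Aronszajn trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an inaccessible cardinal we construct a model of GCH with no Kurepa trees in which adding any real, while preserving $\omega_1$ and $\omega_2$, creates a Kurepa tree. From a weakly compact cardinal we construct a model in which $\omega_2$ has the tree property, but every nontrivial ccc forcing adds a special $\omega_2$-Aronszajn tree. We also show that a Cohen real can destroy the tree property at $\aleph_{\omega+1}$, with $\aleph_\omega$ a strong limit. In contrast, over the Lévy model no $\omega_1$-preserving forcing of size $\omega_1$ adds a Kurepa tree.

## 1. Introduction

A *$\kappa$-tree* is a tree of height $\kappa$ whose levels have size less than $\kappa$. The *tree property* $\mathrm{TP}(\kappa)$ says that every $\kappa$-tree has a cofinal branch. A *Kurepa tree* is an $\omega_1$-tree with more than $\omega_1$ cofinal branches.

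Shelah and Jin [SJ] showed how to plant one tree with many branches while excluding other kinds of trees. Motivated by Shelah's theorem that a Cohen real adds a Suslin tree, they went on to ask whether a small forcing can create a Kurepa tree over a model that has none [JS]. The best previous results on this question, and on its analogue for the tree property, are as follows.

* Jin and Shelah [JS] showed that an $\omega$-distributive forcing of size $\omega_1$ can create a Kurepa tree. Krueger and Stejskalová [KS] showed that a Suslin tree can do so. Neither forcing adds reals.
* Whether a Cohen real can create a Kurepa tree or an $\omega_2$-Aronszajn tree is stated as open by Honzik, Lambie-Hanson and Stejskalová [HLS]. The 2026 paper [LS] records that the first question remains open, and that it is unknown whether *any* ccc forcing can destroy $\mathrm{TP}(\omega_2)$. Preservation theorems under additional hypotheses appear in [Un, HS, HLS].
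* Hayut and Magidor [HM] showed that collapsing $\omega_1$ can destroy $\mathrm{TP}(\aleph_{\omega+1})$. Their Questions 2 and 3 ask whether a small cardinal-preserving forcing, or a Cohen real, can do so. They single out the case where $\aleph_\omega$ is a strong limit.
* Over the Lévy model, Jin and Shelah [JS] showed that many $\omega_1$-preserving forcings of size $\omega_1$, including all $\omega$-proper ones, add no Kurepa tree. They left the general case open.

We settle these problems. An *outer model* of $W$ is a transitive model of ZFC that contains $W$ and has the same ordinals.

**Theorem A.** If ZFC is consistent with an inaccessible cardinal, then there is a model $W$ of GCH such that:

1. $W$ has no Kurepa trees.
2. Every outer model of $W$ with a new real and the same $\omega_1$ and $\omega_2$ has a Kurepa tree.

In particular, Cohen, random and Sacks forcing each add a Kurepa tree over $W$.

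**Theorem B.** If there is a weakly compact cardinal, then there is a forcing extension $W$ such that:

1. $W\models \mathrm{MA}+2^{\aleph_0}=\aleph_2+\mathrm{TP}(\omega_2)$.
2. Every outer model of $W$ with a new real and the same $\omega_1$ and $\omega_2$ has a special $\omega_2$-Aronszajn tree. This applies to every nontrivial ccc extension of $W$.

The large cardinal hypotheses of Theorems A and B are optimal, since they are already needed for the respective clauses (1).

**Theorem C.** If there are infinitely many supercompact cardinals, then there is a forcing extension in which:

1. $\aleph_\omega$ is a strong limit and $\mathrm{TP}(\aleph_{\omega+1})$ holds.
2. Every forcing that adds a real, and is either ccc or of size at most $\aleph_\omega$, adds an $\aleph_{\omega+1}$-Suslin tree.

**Theorem D.** Let $\lambda$ be inaccessible, and let $W$ be a generic extension by $\mathrm{Col}(\omega_1,{<}\lambda)$. No $\omega_1$-preserving forcing of size at most $\omega_1$ in $W$ adds a Kurepa tree.

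Theorem 6.3 gives a general destructibility result for regular cardinals $\kappa$ such that $\mu^{\aleph_0}\ge\kappa$ for some $\mu<\kappa$. This arithmetic condition is necessary.

**The idea.** We plant a *name* for a tree, depending continuously on a real. The difficulty is to show that adding names for its branches adds no branch to an actual tree. Silver's splitting argument would require lower bounds for continuum many decreasing sequences of conditions, whereas the named tree must have small levels. We show that all the splitting can be done in smaller and smaller neighbourhoods of one point $z\in2^\omega$. The continuum many limits then take only finitely many values at each real other than $z$, so the named tree has room for all of them.

The forcing of Section 3 is modelled on the homogeneous tree and its countable support power in [SJ]. Section 5 uses Baumgartner's specialization argument [Ba]. Section 6 adapts Kunen's factorization of Cohen forcing at $\kappa$ [Ku].

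**Conventions.** "$\kappa$-closed" means that decreasing sequences of length less than $\kappa$ have lower bounds. "Adds no $\mu$-sequences" refers to sequences of ground model elements. Standard facts about forcing and embeddings can be found in [Je, Cu].

## 2. The branch lemma

### Fusion modules

Let $\mathbb B$ be the countable ring of continuous functions $2^\omega\to\mathbb Z/2$. Each element depends on finitely many coordinates, so it can be evaluated at reals of outer models. Let $u_{z,n}\in\mathbb B$ be the characteristic function of $\{r:r{\restriction}n=z{\restriction}n\}$.

For $f:X\to\mathbb B$, the *support* of $f$ is $\{\xi:f(\xi)\neq0\}$. For a real $r$, define $f^r:X\to2$ by $f^r(\xi)=f(\xi)(r)$.

A *fusion module* on $X$ is a $\mathbb B$-submodule $N\subseteq\mathbb B^X$ with the following property. If $z\in2^\omega$, the elements $e_n\in N$ $(n<\omega)$ have pairwise disjoint supports, and $e_n=u_{z,n}e_n$ for all $n$, then $\sum_ne_n\in N$.

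Let $H$ be an additive group of countably supported functions $X\to\mathbb B$. Define $\overline H$ to be the set of countably supported $f:X\to\mathbb B$ for which there are a countable subgroup $H'\subseteq H$ and a countable $E\subseteq2^\omega$ with
$$\forall r\in2^\omega\setminus E\ \ \exists h\in H'\ \ (f^r=h^r).\tag{1}$$

**Lemma 2.1.**

(a) $\overline H$ is a fusion module containing $H$.

(b) Let $Y\subseteq X$, and let $J$ be a group of countably supported functions on $Y$. If $h{\restriction}Y\in\overline J$ for all $h\in H$, then $f{\restriction}Y\in\overline J$ for all $f\in\overline H$.

(c) Statement (1) persists to outer models. In particular, if $f\in\overline H$ and $r$ is a new real, then $f^r\in\{h^r:h\in H\}$.

*Proof.* (a) Countably many members of $\overline H$ have a common witness $(H',E)$. We have $(f+f')^r=f^r+f'^r$ and $(uf)^r\in\{0,f^r\}$, so $\overline H$ is a module. For a fusion sum at $z$ and any $r\neq z$, only finitely many $e_n^r$ are nonzero. So $(H',E\cup\{z\})$ is a witness for the sum.

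(b) Combine a witness $(H',E)$ for $f$ with witnesses for the countably many $h{\restriction}Y$, $h\in H'$.

(c) Only countably many coordinates are involved in (1), so it is $\Pi^1_1$ in a real code for its parameters. Apply Mostowski absoluteness. ∎

### Translation posets

Let $\mu$ be an infinite cardinal, $N$ a fusion module on $X$, and $\mathcal D$ a family of subsets of $X$. Let $\mathbb Q$ be a nonempty set of $\mathbb B$-valued functions with domains in $\mathcal D$, ordered by reverse inclusion. Write $q+d$ for $q+(d{\restriction}\operatorname{dom}q)$.

We call $\mathbb Q$ a *$\mu$-translation poset* if the following hold.

* **(T1)** Any $\mu$ members of $\mathcal D$ are contained in a single member. The support of each $d\in N$ is contained in a member of $\mathcal D$.
* **(T2)** If $q\in\mathbb Q$ and $d\in N$, then $q+d\in\mathbb Q$.
* **(T3)** If $q,q'\in\mathbb Q$ and $\operatorname{dom}q\subseteq\operatorname{dom}q'$, then $q-(q'{\restriction}\operatorname{dom}q)$, extended by zeros, is in $N$.
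* **(T4)** For each $A\in\mathcal D$, the conditions whose domain contains $A$ are dense.

Put $N_A=\{d\in N:d{\restriction}A=0\}$.

Translation by $d\in N$ is an automorphism of $\mathbb Q$. So if $G$ is generic, then $G+d$ is generic and $V[G+d]=V[G]$. By (T3) and (T4), every condition $q$ belongs to some $G+d$. If $q$ extends $q_0\in G$, we can take $d\in N_{\operatorname{dom}q_0}$. It follows that a statement with ground model parameters that holds in one generic extension is forced by every condition. We call this *homogeneity*.

**Lemma 2.2 (Branch lemma).** Let $\mathbb Q$ be a $\mu$-translation poset that adds no $\mu$-sequences. In $V$, let $Y$ be a set, and for each $y\in[Y]^{\le\mu}$ let $Z_y\subseteq2^y$ have size less than $\mu^{\aleph_0}$. If $b:Y\to2$ belongs to a $\mathbb Q$-generic extension and $b{\restriction}y\in Z_y$ for all $y$, then $b\in V$.

In particular, $\mathbb Q$ adds no cofinal branch to a tree whose height has cofinality greater than $\mu$ and whose levels have size less than $\mu^{\aleph_0}$.

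*Proof.* To deduce the last assertion, let $Y$ be the tree. Given $y$, fix a level above all of $y$, and let $Z_y$ consist of the traces on $y$ of the predecessor sets of nodes on that level.

Suppose the first assertion fails. By homogeneity there is a name $\dot b$ that every condition forces to be a counterexample. Fix a generic $G$ and work in $V[G]$. Write $b_d=\dot b^{G+d}$ for $d\in N$. Since no $\mu$-sequences are added, (T1) still holds in $V[G]$.

Call $u\in\mathbb B$ *inert for* a generic filter $G'$ if there is $A\in\mathcal D$ such that
$$\dot b^{G'+ue}=\dot b^{G'}\quad\text{for all }e\in N_A.$$
This is a statement in $V[G']$ about $G'$ and ground model parameters, so the forcing theorem applies to it. Any member of $\mathcal D$ containing a witness $A$ is also a witness.

*Step 1. The elements inert for $G$ form a proper ideal of $\mathbb B$.*

Zero is inert. A multiple of an inert element is inert, because $N_A$ is a module.

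Let $u$ and $v$ be inert, with common witness $A$. Choose $q\in G$ forcing that $A$ is a witness for $u$, and choose $A'\in\mathcal D$ containing $A\cup\operatorname{dom}q$. For $e\in N_{A'}$ we have $q\in G+ve$, and so
$$b_{ve+ue}=b_{ve}=b_0.$$
Thus $u+v$ is inert.

Suppose $1$ is inert, with witness $A$. Take $q_0\in G$ whose domain contains $A$. Every $q\le q_0$ lies in $G+d$ for some $d\in N_A$, and $b_d=b_0$. So any value of $\dot b$ decided by such a $q$ agrees with $b_0$. Hence $q_0$ decides every value of $\dot b$, contradicting $b_0\notin V$.

*Step 2. Choosing a point.*

By Step 1 and compactness of $2^\omega$, there is $z$ such that no $u_n:=u_{z,n}$ is inert for $G$. No reals are added, so $z\in V$. Choose $q_*\in G$ forcing this property of $z$, and put $A_0=\operatorname{dom}q_*$. If $d\in N_{A_0}$, then $q_*\in G+d$, so no $u_n$ is inert for $G+d$.

*Step 3. For $d\in N_{A_0}$, $A\in\mathcal D$ and $n<\omega$, there are $e_i\in u_nN_A$ $(i<\mu)$ such that the $b_{d+e_i}$ are pairwise distinct.*

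We recursively choose $e_i$ and $\eta_i\in Y$ with $b_{d+e_i}(\eta_i)\neq b_d(\eta_i)$. At stage $i$, choose for each $j<i$ a condition in $G+d$ deciding $\dot b(\eta_j)$. Let $A'\in\mathcal D$ contain $A$ and the domains of these conditions.

Since $u_n$ is not inert for $G+d$, there is $e_i\in u_nN_{A'}$ with $b_{d+e_i}\ne b_d$. Let $\eta_i$ be a point of difference. For $j<i$, the choice of $A'$ gives
$$b_{d+e_i}(\eta_j)=b_d(\eta_j)\neq b_{d+e_j}(\eta_j).$$

*Step 4. Fusion.*

We construct increasing sets $A_n\in\mathcal D$ and elements $d_s\in N_{A_0}$ for $s\in\mu^{<\omega}$, starting with $d_\emptyset=0$.

At stage $n$, apply Step 3 to $d_s$, $A_n$ and $n$, for each $s\in\mu^n$. This gives $e_{s^\frown i}\in u_nN_{A_n}$ for $i<\mu$. Put $d_{s^\frown i}=d_s+e_{s^\frown i}$. For $i\ne j$ choose

* a point $\eta_{s,i,j}=\eta_{s,j,i}\in Y$ at which $b_{d_{s^\frown i}}$ and $b_{d_{s^\frown j}}$ differ, and
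* a condition $w_{s,i,j}\in G+d_{s^\frown i}$ deciding $\dot b(\eta_{s,i,j})$.

Let $A_{n+1}$ contain $A_n$, the supports of all these $e_{s^\frown i}$, and the domains of all these $w_{s,i,j}$.

Finally, let $y$ be the set of all the points $\eta_{s,i,j}$, and take $q\in G$ whose domain contains every $A_n$. We have chosen at most $\mu$ elements of $V$, so the whole indexed system belongs to $V$.

Now work in $V$. For $x\in\mu^\omega$, the support of $e_{x\restriction(n+1)}$ lies in $A_{n+1}\setminus A_n$. Therefore
$$d_x=\sum_ne_{x\restriction(n+1)}\in N,$$
and $q_x=q+d_x$ is a condition. On $A_{n+1}$ it agrees with $q+d_{x\restriction(n+1)}$. Hence it extends $w_{x\restriction n,\,x(n),\,j}$ for every $j\ne x(n)$.

So for $x\ne x'$, the conditions $q_x$ and $q_{x'}$ force different values of $\dot b$ at some point of $y$. Extending each $q_x$ to decide $\dot b{\restriction}y$ gives an injection of $\mu^\omega$ into $Z_y$. This is a contradiction. ∎

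## 3. A generic tree of names

Let $\kappa\in\{\omega_1,\omega_2\}$. For $\alpha<\beta$ we regard $\mathbb B^\alpha$ as a subgroup of $\mathbb B^\beta$, by padding with zeros. Functions used as forcing conditions, however, keep their domains.

A condition in $\mathbb H_\kappa$ is a sequence $p=\langle H_\alpha:\alpha\le\delta_p\rangle$, of *height* $\delta_p<\kappa$, satisfying the following.

* **(H1)** $H_\alpha$ is a group of fewer than $\kappa$ countably supported functions $\alpha\to\mathbb B$, containing all finitely supported ones.
* **(H2)** If $\alpha<\beta$, then $H_\alpha\subseteq H_\beta$, and $h{\restriction}\alpha\in\overline{H_\alpha}$ for all $h\in H_\beta$.
* **(H3)** If $\beta\le\delta_p$ has cofinality $\omega_1$, then there is $f:\beta\to\mathbb B$, taking the value $1$ cofinally often, with $f{\restriction}\alpha\in\overline{H_\alpha}$ for all $\alpha<\beta$.

The order is end-extension. Clause (H3) is vacuous when $\kappa=\omega_1$.

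Write $T_\alpha=\overline{H_\alpha}\subseteq\mathbb B^\alpha$. By Lemma 2.1, each $T_\alpha$ is a fusion module closed under finite changes. For $\alpha<\beta$, restriction maps $T_\beta$ into $T_\alpha$, and padding maps $T_\alpha$ into $T_\beta$. For limit $\delta$, call $f:\delta\to\mathbb B$ a *thread* if $f{\restriction}\alpha\in T_\alpha$ for all $\alpha<\delta$.

There are three ways to put a new top level on a sequence satisfying (H1)–(H3). In each case the required properties follow at once, since restriction is additive.

* **(E1)** At a successor, let $H_{\delta+1}=\{h\in\mathbb B^{\delta+1}:h{\restriction}\delta\in H_\delta\}$.
* **(E2)** If $\operatorname{cf}\delta=\omega$, let $H_\delta$ be generated by $\bigcup_{\alpha<\delta}H_\alpha$ and any countable set of threads. These threads have countable support.
* **(E3)** If $\operatorname{cf}\delta=\omega_1$ and some thread takes the value $1$ cofinally often, let $H_\delta=\bigcup_{\alpha<\delta}H_\alpha$.

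**Lemma 3.1.** $\mathbb H_\kappa$ is $\sigma$-closed and adds no sequences of length less than $\kappa$. Its generic sequence $\vec H$ has length $\kappa$.

*Proof.* Countable closure follows from (E2).

Let $\kappa=\omega_2$, and let $O_i$ $(i<\omega_1)$ be dense open sets. Below a given condition, build decreasing conditions $p_i$ and end-extending functions $t_i\in T^{p_i}_{\delta_{p_i}}$. Choose $p_{i+1}\in O_i$ properly extending $p_i$, and let $t_{i+1}$ be $t_i$ followed by a $1$ and then zeros. At countable limits, take the union of the earlier $t_j$ and apply (E2) to it. At the end, (E3) gives a lower bound.

Thus for either value of $\kappa$, fewer than $\kappa$ dense open sets have dense intersection. Together with (E1), this shows by induction on $\beta<\kappa$ that the conditions of height at least $\beta$ are dense. ∎

Let $I\in V$. In $V[\vec H]$, let $\mathbb Q_I$ consist of the functions
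$$q:\bigcup_{i\in a}\{i\}\times\alpha_i\to\mathbb B,$$
where $a\subseteq I$ is countable, $\alpha_i<\kappa$, and each column $q(i,\cdot)$ belongs to $T_{\alpha_i}$. Order it by reverse inclusion. For $J\subseteq I$ we have $\mathbb Q_I\cong\mathbb Q_J\times\mathbb Q_{I\setminus J}$.

The generic adds functions $g_i:\kappa\to\mathbb B$ with $g_i{\restriction}\alpha\in T_\alpha$ for all $\alpha<\kappa$. By density, each $g_i$ takes the value $1$ cofinally often. Also, for $i\ne j$ there is $\xi$ with $g_i(\xi)=0$ and $g_j(\xi)=1$.

**Lemma 3.2.** $\mathbb Q_I$ is an $\omega$-translation poset in $V[\vec H]$, and in every extension with no new countable sequences. The iteration $\mathbb H_\kappa*\dot{\mathbb Q}_I$ has a $\sigma$-closed dense subset.

*Proof.* Let $X=I\times\kappa$, let $\mathcal D$ be the set of domains of conditions, and let $N$ be the set of conditions extended by zeros. Countably many members of $N$ have only countably many nonzero columns, and these all lie in a single $T_\alpha$. So $N$ is a fusion module. Properties (T1)–(T4) follow from the restriction and padding properties of the groups $T_\alpha$.

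Let $D_I$ be the set of pairs $(p,q)\in V$ such that $\operatorname{dom}q=a\times\delta_p$ for a countable $a\subseteq I$, and all columns of $q$ lie in $T^p_{\delta_p}$. This set is dense: decide the second coordinate, make the first tall enough, and pad.

Given a decreasing $\omega$-sequence in $D_I$, take the union $q$ of the second coordinates. If the heights are eventually constant, this gives a lower bound. Otherwise apply (E2) to the columns of $q$. ∎

## 4. Proof of Theorem A

Assume GCH and let $\lambda$ be inaccessible. Let $W=V[L][\vec H][G]$ be a generic extension by
$$\mathrm{Col}(\omega_1,{<}\lambda)\times(\mathbb H_{\omega_1}*\dot{\mathbb Q}_\lambda).$$

The dense set $D_\lambda$ is $\lambda$-Knaster. Indeed, among any $\lambda$ conditions there are $\lambda$ with the same first coordinate, whose sets of columns form a $\Delta$-system, and which agree on the root. Any two of these are compatible.

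So the whole forcing has a dense subset of size $\lambda$ that is $\sigma$-closed and $\lambda$-cc. Hence $W$ has no new countable sequences, $\omega_2^W=\lambda$, and GCH holds in $W$.

**There are no Kurepa trees in $W$.** Let $K\in W$ be an $\omega_1$-tree with underlying set $\omega_1$. By the chain condition, for some $\theta<\lambda$,
$$K\in M:=V[L{\restriction}\theta][\vec H][G{\restriction}\theta].$$
The model $M$ is an extension of $V$ by a forcing of size less than $\lambda$. So $K$ has fewer than $\lambda$ cofinal branches in $M$.

We pass from $M$ to $W$ in two steps. The first is $\mathbb Q_{\lambda\setminus\theta}$. In $M$ this is an $\omega$-translation poset that adds no countable sequences. By Lemma 2.2 with $\mu=\omega$, it adds no cofinal branch to $K$.

The second step is the rest of the Lévy collapse. It is still $\sigma$-closed, so by Silver's lemma it adds no cofinal branch to an $\omega_1$-tree. Thus $K$ has at most $\omega_1$ cofinal branches in $W$.

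**Every new real gives a Kurepa tree.** Let $W'$ be an outer model of $W$ with the same $\omega_1$ and $\omega_2$, and let $r\in W'\setminus W$ be a real. The functions $g_i^r:\omega_1\to2$ for $i<\lambda$ are pairwise distinct. By Lemma 2.1(c), for each $\alpha<\omega_1$,
$$\{g_i^r{\restriction}\alpha:i<\lambda\}\subseteq\{h^r:h\in H_\alpha\}.$$
The right side is countable. So the proper initial segments of the $g_i^r$ form a Kurepa tree in $W'$. ∎

## 5. Proof of Theorem B

We use the theorem of Baumgartner, Malitz and Reinhardt [BMR] that a tree with no uncountable chain can be made a union of countably many antichains by a ccc forcing. Such a *special* tree has no uncountable chain in any extension preserving $\omega_1$.

### The model

Let $\lambda$ be weakly compact. Let $\mathbb P$ be a countable support iteration of length $\lambda$ in which every stage consists of the following three steps, each defined in the current model.

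1. Force with $\mathbb H_{\omega_2}*\dot{\mathbb Q}_{\{0\}}$.
2. Specialize, by ccc forcing, the disjoint union of all trees on $\omega_1$ that have no uncountable chain.
3. Force $\mathrm{MA}_{\omega_1}$ with a ccc poset of size less than $\lambda$.

Each iterand is proper and has size less than $\lambda$. So $\mathbb P$ is proper and $\lambda$-cc, and we may regard it as a subset of $V_\lambda$.

The function added in step 1 has support cofinal in the current $\omega_2$, and all its proper initial segments have countable support. Since step 1 adds no countable sequences, it gives that ordinal cofinality and cardinality $\omega_1$. This happens at every stage, so $\lambda=\omega_2$ in the extension $V[G]$.

A ccc poset on $\omega_1$ in $V[G]$, together with $\omega_1$ dense sets, appears at some stage. It is ccc at the end of that stage, where $\mathrm{MA}_{\omega_1}$ holds. Hence $V[G]\models\mathrm{MA}_{\omega_1}$. Counting names gives $2^{\aleph_0}=\lambda$.

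Let $\vec H$ be $\mathbb H_{\omega_2}$-generic over $V[G]$, and put $W=V[G][\vec H]$. No $\omega_1$-sequences are added, so $W\models\mathrm{MA}+2^{\aleph_0}=\aleph_2=\lambda$.

### The tree property

Suppose $K\in W$ is a $\lambda$-tree with no cofinal branch. We may assume that its $\alpha$th level is a subset of $\{\alpha\}\times\omega_1$. By the $\lambda$-cc of $\mathbb P$, we may regard $\mathbb P*\dot{\mathbb H}_{\omega_2}$ and a name $\dot K$ for $K$ as subsets of $V_\lambda$.

Take a transitive model $M$ of a sufficiently large finite fragment of ZFC, of size $\lambda$ and closed under sequences of length less than $\lambda$, containing $V_\lambda$, the iteration and $\dot K$. By weak compactness there are a transitive $M^*$ and an elementary $j:M\to M^*$ with critical point $\lambda$. Note that $\dot K=j(\dot K)\cap V_\lambda\in M^*$.

The first $\lambda$ stages of $j(\mathbb P)$ form $\mathbb P$. The models $M[G]$, $M^*[G]$ and $V[G]$ have the same sets of hereditary size less than $\lambda$, so they compute $\mathbb H_{\omega_2}$ identically. We can therefore use $\vec H$ as the first generic object at stage $\lambda$ of $j(\mathbb P)$.

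Let $g$ be $\mathbb Q_{\{0\}}$-generic over $M^*[G][\vec H]$. In $M^*[G][\vec H]$, the tree $K$ has no cofinal branch, and its levels have size less than $2^{\aleph_0}$. By Lemmas 3.2 and 2.2, it still has no cofinal branch in $M^*[G][\vec H][g]$.

In that model, restrict $K$ to a cofinal set of levels of order type $\omega_1$. The resulting tree $K'$ has size $\omega_1$ and no uncountable chain. So step 2 of stage $\lambda$ specializes it. Continue to a $j(\mathbb P)$-generic $G^*$ over $M^*$, and lift the embedding to $j:M[G]\to M^*[G^*]$.

Every condition $p$ that is an initial segment of $\vec H$ has hereditary size at most $\omega_1$ in $M[G]$. So $j(p)=p$, and $p$ is a condition of $j(\mathbb H_{\omega_2})$. In $M^*[G^*]$, the ordinal $\lambda$ has cofinality $\omega_1$, and $g$ is still a thread by Lemma 2.1(c). By (E3), $\vec H$ extends to a condition of $j(\mathbb H_{\omega_2})$.

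Force below this condition and lift again, to
$$j:M[G][\vec H]\to M^*[G^*][\vec H^*].$$
The first $\lambda$ levels of $j(K)$ form $K$. The predecessors of a node on level $\lambda$ give a chain of length $\omega_1$ in $K'$. But $K'$ is special, and $M^*[G^*][\vec H^*]$ has the same $\omega_1$ as $M^*$. This contradiction proves $\mathrm{TP}(\omega_2)$ in $W$.

### Adding a real

By a theorem of Jensen [Jn], there is a special $\omega_2$-Aronszajn tree if and only if $\square^*_{\omega_1}$ holds. This principle asserts that there are families $\mathcal C_\alpha$, for limit $\alpha<\omega_2$, such that:

* $\mathcal C_\alpha$ is a nonempty family of at most $\omega_1$ clubs in $\alpha$, each of order type at most $\omega_1$;
* if $C\in\mathcal C_\beta$ and $\alpha<\beta$ is a limit point of $C$, then $C\cap\alpha\in\mathcal C_\alpha$.

Let $W'$ be an outer model of $W$ with the same $\omega_1$ and $\omega_2$, containing a new real $r$. In $W$, choose a witness $f_\beta$ to (H3) for each $\beta<\omega_2$ of cofinality $\omega_1$. In $W'$, let $C_\beta$ be the closure in $\beta$ of $\{\xi:f_\beta^r(\xi)=1\}$. This is a club whose proper initial segments are countable. For $\beta$ of cofinality $\omega$, let $C_\beta$ be any cofinal set of order type $\omega$. Put
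$$\mathcal C_\alpha=\{C_\beta\cap\alpha:\ \alpha\le\beta<\omega_2,\ \beta\text{ limit},\ \sup(C_\beta\cap\alpha)=\alpha\}.$$

If $\beta>\alpha$ contributes to $\mathcal C_\alpha$, then $\operatorname{cf}\beta=\omega_1$, and $C_\beta\cap\alpha$ is determined by $f^r_\beta{\restriction}\alpha$. By Lemma 2.1(c), that function belongs to $\{h^r:h\in H_\alpha\}$. So $|\mathcal C_\alpha|\le\omega_1$, and $\square^*_{\omega_1}$ holds in $W'$.

Finally, every nontrivial ccc extension of $W$ contains a new real. Otherwise $W$ would have an atomless, ccc, $\omega$-distributive complete Boolean algebra. It would then have a Suslin tree, contradicting $\mathrm{MA}_{\omega_1}$. ∎

## 6. Adding higher Suslin trees with a real

Let $\kappa$ be regular and uncountable. For $\alpha\le\kappa$, let $F_\alpha$ be the group of finitely supported functions $\alpha\to\mathbb B$. Call a sequence of functions $f_\alpha:\alpha\to\mathbb B$ *coherent* if
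$$f_\beta{\restriction}\alpha-f_\alpha\in\overline{F_\alpha}\quad\text{whenever }\alpha<\beta.$$
A coherent sequence of length $\kappa$ determines the poset
$$S=\bigcup_{\alpha<\kappa}\big(f_\alpha+\overline{F_\alpha}\big),$$
ordered by end-extension. For every infinite $\mu<\kappa$, this is a $\mu$-translation poset, with $N=\overline{F_\kappa}$ and $\mathcal D$ the set of ordinals below $\kappa$.

**Proposition 6.1.** In a model $W$, suppose that $S$ is as above and adds no sequences of length less than $\kappa$.

(a) If $\mu^{\aleph_0}\ge\kappa$ for some $\mu<\kappa$, then $S$ adds no cofinal branch to any $\kappa$-tree.

(b) Let $R$ be a forcing that has size less than $\kappa$, or is $\theta$-cc for some $\theta<\kappa$. Every $R$-generic extension containing a new real contains a $\kappa$-Suslin tree.

*Proof.* Part (a) is Lemma 2.2.

For (b), let $r$ be a new real in an $R$-generic extension $W[J]$. By Lemma 2.1(c), $f^r_\beta{\restriction}\alpha$ and $f^r_\alpha$ differ finitely. Hence
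$$S^r=\{v\in2^\alpha:\ \alpha<\kappa\text{ and }v\text{ differs finitely from }f^r_\alpha\}$$
is a $\kappa$-tree in which every node has two immediate successors. Also $t^r\in S^r$ for all $t\in S$. It suffices to show that every maximal antichain $A\subseteq S^r$ in $W[J]$ has size less than $\kappa$.

Let $g:\kappa\to\mathbb B$ be $S$-generic over $W[J]$. The hypothesis on $R$ still holds in $W[g]$, since no short sequences are added. So $\kappa$ is regular in $W[g][J]=W[J][g]$.

For finite $a\subseteq\kappa$, let $1_a$ be its characteristic function. We claim that $g^r+1_a$ extends a member of $A$. Let $t\in S$ have length $\alpha$, with $a\subseteq\alpha$. By maximality of $A$, the node $t^r+1_a$ has an extension $v=f^r_\beta+1_c$, with $c$ finite, that extends a member of $A$. Then
$$t'=t\cup\big((f_\beta+1_c){\restriction}[\alpha,\beta)\big)$$
belongs to $S$, and $(t')^r+1_a=v$. The claim follows by density.

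By regularity, there is $\delta<\kappa$ such that $(g^r+1_a){\restriction}\delta$ extends a member of $A$ for every finite $a\subseteq\delta$. These are all the nodes on level $\delta$ of $S^r$. So $A$ has no member above that level, and $|A|<\kappa$. ∎

Let $\mathbb C_\kappa$ be the poset of coherent sequences $p=\langle f_\alpha:\alpha\le\delta_p\rangle$ with $\delta_p<\kappa$, ordered by end-extension. Padding the last function with zeros extends a condition to any height. So $\mathbb C_\kappa$ adds a coherent sequence of length $\kappa$. Let $\dot S$ name the associated poset.

**Lemma 6.2.** If $\kappa^{<\kappa}=\kappa$, then $\mathbb C_\kappa*\dot S$ is forcing equivalent to $\mathrm{Add}(\kappa,1)$.

*Proof.* For the moment, define $\dot S$ using the ground model groups $\overline{F_\alpha}$. Let $D$ consist of the pairs $(p,t)$ with $t\in f^p_{\delta_p}+\overline{F_{\delta_p}}$. This set is dense: decide $t$, arrange that $\operatorname{dom}t\le\delta_p$, and extend $t$ by the remaining values of $f^p_{\delta_p}$.

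The set $D$ is $\kappa$-closed. Given a short decreasing sequence with no last height, use the union of the second coordinates both as the new top function and as the new second coordinate.

Moreover, $D$ is a tree of size $\kappa$ in which every node has at least two immediate successors. Every separative, atomless, $\kappa$-closed poset of size $\kappa$ is equivalent to $\mathrm{Add}(\kappa,1)$ [Cu, §14]. In particular no countable sequences are added, so the groups $\overline{F_\alpha}$ are unchanged in the extension. ∎

**Theorem 6.3.** Suppose that $\kappa=\kappa^{<\kappa}$ is uncountable, that $\mu^{\aleph_0}\ge\kappa$ for some $\mu<\kappa$, and that $\mathrm{Add}(\kappa,1)$ forces $\mathrm{TP}(\kappa)$. Then $\mathbb C_\kappa$ adds no sequences of length less than $\kappa$, and it forces both $\mathrm{TP}(\kappa)$ and the conclusion of Proposition 6.1(b). In particular, over this extension a Cohen real adds a $\kappa$-Suslin tree.

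*Proof.* Let $W$ be the extension. By Lemma 6.2, every $\kappa$-tree in $W$ has a cofinal branch after forcing with $S$. By Proposition 6.1(a), that branch is in $W$. The rest follows from Lemma 6.2 and Proposition 6.1(b). ∎

For example, the hypotheses hold at $\kappa=\omega_2$ under PFA. Indeed, PFA implies $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$ and $\mathrm{TP}(\omega_2)$, and it is preserved by $\omega_2$-closed forcing [KY]. We obtain a model of $\mathrm{MA}+\mathrm{TP}(\omega_2)$ in which every nontrivial ccc forcing adds an $\omega_2$-Suslin tree.

**Remark 6.4.** The hypothesis on $\mu$ is necessary, by a standard argument. Suppose $\mathrm{TP}(\kappa)$ holds and $\mu^{\aleph_0}<\kappa$ for all $\mu<\kappa$. Let $\dot K$ be a Cohen name for a $\kappa$-tree. For each $\alpha$ there are fewer than $\kappa$ names for nodes on level $\alpha$, up to forced equality. Under the forced order these names form a $\kappa$-tree. A cofinal branch of it names a cofinal branch of $\dot K$.

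## 7. Proof of Theorem C

The known models of $\mathrm{TP}(\aleph_{\omega+1})$ do not directly supply the hypothesis of Theorem 6.3, so a further argument is needed. We use two published theorems.

**Fact 7.1** (Neeman [Ne, §3]; see also [Fo]). Let $\langle\kappa_n:n<\omega\rangle$ be an increasing sequence of Laver-indestructible supercompact cardinals, with supremum $\nu$. Let $\mathbb M=\prod_n\mathrm{Col}(\kappa_n,{<}\kappa_{n+1})$, with full support. There is an infinite cardinal $\rho<\kappa_0$ such that, for
$$\mathbb L=\mathrm{Col}(\omega,\rho)\times\mathrm{Col}(\rho^+,{<}\kappa_0),$$
the product $\mathbb L\times\mathbb M$ forces the tree property at $\nu^+=\aleph_{\omega+1}$. In this extension $\nu=\aleph_\omega$ is a strong limit.

**Fact 7.2** (Magidor and Shelah [MS, Theorem 2.1]). Let $\nu$ be singular of cofinality $\omega$. Suppose $|P|\le\rho<\nu$ and $Q$ is $\rho^+$-closed. If $K$ is a $\nu^+$-tree in $V^P$, then every cofinal branch of $K$ in $V^{P\times Q}$ is in $V^P$.

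By Laver's preparation, we may assume that $V$ satisfies the hypothesis of Fact 7.1. Put $\lambda=\nu^+$. By Solovay's theorem, $2^\nu=\lambda$.

Apply Fact 7.1 after forcing with $\mathrm{Add}(\lambda,1)$. This forcing is homogeneous, preserves the hypothesis, and does not change the collapses. So we can fix $\rho$ such that $\mathrm{Add}(\lambda,1)\times\mathbb L\times\mathbb M$ forces $\mathrm{TP}(\lambda)$.

In $V$, let $\mathbb E$ be the Boolean completion of $\mathbb L$, so $|\mathbb E|<\nu$. Let $\mathbb A=\mathbb E^{<\lambda}$, ordered by end-extension. It is equivalent to $\mathrm{Add}(\lambda,1)$. Take mutually generic $L\subseteq\mathbb E$, $M\subseteq\mathbb M$ and $a:\lambda\to\mathbb E$, and put $U=V[L][M]$. Then $\mathrm{TP}(\lambda)$ holds in $U[a]$.

**Claim 7.3.** $\mathbb A$ adds no $\nu$-sequences over $U$.

*Proof.* For each $n\geq1$, in $V[M{\restriction}[n,\omega)]$ the poset $\mathbb A$ is $\kappa_n$-closed and $\mathbb L\times(\mathbb M{\restriction}n)$ is $\kappa_n$-cc. By Easton's lemma, in $U$ any fewer than $\kappa_n$ dense open subsets of $\mathbb A$ have dense intersection. A family of $\nu$ dense open sets is a countable union of such families, so it too has dense intersection. ∎

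For an $\mathbb E$-valued sequence $t$, let $t/L$ be the binary sequence with $(t/L)(\xi)=1$ exactly when $t(\xi)\in L$. Every binary sequence in $V[L]$ of length less than $\lambda$ is $t/L$ for some $t\in\mathbb A$. Hence $t\mapsto t/L$ is a projection from $\mathbb A$ onto $\mathrm{Add}(\lambda,1)^{V[L]}$. So $h=a/L$ is generic for the latter poset over $U$.

**Claim 7.4.** $\mathrm{TP}(\lambda)$ holds in $U[h]$.

*Proof.* Let $K\in U[h]$ be a $\lambda$-tree on $\lambda$, and let $b\in U[a]$ be a cofinal branch. We show that $b\in U[h]$.

For $u\in\mathbb E$, let $a_u(\xi)=a(\xi)\wedge u$, and let $\mathbb A_u=((\mathbb E{\restriction}u)^{<\lambda})^V$. The poset $\mathbb A$ embeds densely in $\mathbb A_u\times\mathbb A_{\neg u}$, and $U[a]=U[a_u][a_{\neg u}]$.

Let $u\in L$. Then $h=a_u/L$, so $K\in U[a_u]$. Write $L_0$ and $L_1$ for the generics on the two factors of $\mathbb L$. The model $V[M][L_1][a_u]$ is a $\rho^+$-closed extension of $V$, so $\mathbb A_{\neg u}$ is $\rho^+$-closed there. Apply Fact 7.2 in that model with $P=\mathrm{Col}(\omega,\rho)$. It gives $b\in U[a_u]$.

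Fix an $\mathbb A$-name $\dot b\in U$ for $b$. For each $u\in L$ there are an $\mathbb A_u$-name $\dot b_u\in U$ and an initial segment of $a$ forcing that $\dot b$ is the value of $\dot b_u$ under $a_u$. Since $|L|<\lambda$ and $\lambda$ is regular in $U[a]$, a single initial segment $t_0$ works for all $u\in L$. We claim that
$$b=\{x:\ \exists t\in\mathbb A\ (t\supseteq t_0,\ \ t/L\subseteq h,\ \ t\Vdash x\in\dot b)\},\tag{2}$$
where forcing is over $U$.

The inclusion $\subseteq$ is clear. For the other, let $t$ and $x$ be as on the right, and let $\beta$ be the length of $t$. Both $t$ and $a{\restriction}\beta$ belong to $V$, and they have the same quotient by $L$. By genericity of $L$,
$$u=\bigwedge_{\xi<\beta}\neg\big(t(\xi)\mathbin{\triangle}a(\xi)\big)\in L.$$
Let $a'$ be $a$ with its first $\beta$ values replaced by $t$. Then $a'$ is $\mathbb A$-generic over $U$, it extends $t_0$, and $a'_u=a_u$. Therefore
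$$x\in\dot b^{a'}=\dot b_u^{\,a_u}=b.$$
This proves (2), which defines $b$ in $U[h]$. ∎

Now apply Lemma 6.2 in $V[L]$ to write $V[L][h]=V[L][\vec f][g]$, where $\vec f$ is $\mathbb C_\lambda$-generic and $g$ is $S$-generic. Our final model is
$$W=V[L][\vec f][M].$$
By the product lemma, $g$ is $S$-generic over $W$, and $W[g]=U[h]$.

By Easton's lemma, $U$ has no new countable sequences over $V[L]$. Since $U\subseteq W\subseteq W[g]\subseteq U[a]$, Claim 7.3 shows that these four models have the same $\nu$-sequences of ordinals. Consequently $S$ is still the poset associated with $\vec f$ in $W$. By homogeneity, it adds no $\nu$-sequences over $W$.

In $W$, the cardinal $\nu=\aleph_\omega$ is a strong limit, and $\nu^{\aleph_0}\ge\lambda$ by König's theorem. Claim 7.4 and Proposition 6.1(a) give $\mathrm{TP}(\lambda)$ in $W$. Proposition 6.1(b) gives clause (2) of Theorem C. ∎

## 8. Proof of Theorem D

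Let $W=V[L]$ be the Lévy extension. Let $R\in W$ be a forcing on a subset of $\omega_1$, and let $J$ be $R$-generic over $W$ with $\omega_1$ preserved. Then $\omega_2^{W[J]}=\lambda$. Suppose $K\in W[J]$ is a Kurepa tree with underlying set $\omega_1$.

By the $\lambda$-cc, both $R$ and a name for $K$ belong to $V_1=V[L{\restriction}\theta]$ for some $\theta<\lambda$. In $V_1[J]$ the tree $K$ has fewer than $\lambda$ cofinal branches. So it has a cofinal branch $b\in W[J]\setminus V_1[J]$. An $R$-name for $b$ belongs to $V[L{\restriction}\eta]$ for some $\eta\in(\theta,\lambda)$.

By the product lemma, $L{\restriction}[\theta,\eta)$ is generic over $V_1[J]$. Let $Q$ be the part of $\mathrm{Col}(\omega_1,[\theta,\eta))$ below a suitable condition. We then have a $Q$-name $\dot b\in V_1[J]$ that is forced to be a cofinal branch of $K$ outside $V_1[J]$.

Say that $q,q'\in Q$ are *separated below $\gamma$* if, over $V_1[J]$, they force different nodes into $\dot b$ on some level below $\gamma$. Since $\dot b$ is forced to be new, the pairs separated below some $\gamma<\omega_1$ are dense in $Q\times Q$.

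**A system of mutually generic filters.** Work in $W$. There $Q$ is $\sigma$-closed, and the dense open subsets of $Q\times Q$ that lie in $V_1$ can be listed as $\langle O_\xi:\xi<\omega_1\rangle$. We construct $q(a,\alpha)\in Q$, for $\alpha<\omega_1$ and finite $a\subseteq\alpha$, such that:

1. $q(a,\beta)\le q(a\cap\alpha,\alpha)$ whenever $\alpha<\beta$.
2. $(q(a,\alpha),q(a',\alpha))\in O_\xi$ whenever $a\ne a'$ and $\xi<\alpha$.

At stage $\beta$, first take for each $a$ a lower bound of the countable chain $\langle q(a\cap\alpha,\alpha):\alpha<\beta\rangle$. Then meet the countably many requirements in clause 2 one at a time, and take lower bounds again.

For finite $a\subseteq\omega_1$, let $G_a$ be the filter generated by $\{q(a\cap\alpha,\alpha):\alpha<\omega_1\}$. If $a\ne a'$, then $G_a\times G_{a'}$ is generic over $V_1$. It belongs to $W$, so $J$ is generic over $V_1[G_a\times G_{a'}]$. By the product lemma, $G_a\times G_{a'}$ is generic over $V_1[J]$.

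Hence there is $\gamma=\gamma(a,a')<\omega_1$, with $a\cup a'\subseteq\gamma$, such that $q(a,\gamma)$ and $q(a',\gamma)$ are separated below $\gamma$.

**An uncountable level.** Since $\omega_1$ is preserved, in $W[J]$ we can choose countable ordinals $\delta_0<\delta_1<\cdots$ such that $\gamma(a,a')<\delta_n$ for all distinct finite $a,a'\subseteq\delta_n$. Let $\delta=\sup_n\delta_n$.

In $W$, choose a cofinal $\ell\subseteq\delta$ of order type $\omega$. For each $x\subseteq\ell$ in $W$, choose a lower bound $q_x$ of $\langle q(x\cap\alpha,\alpha):\alpha<\delta\rangle$.

If $x\neq x'$, then $x\cap\delta_n$ and $x'\cap\delta_n$ are distinct finite subsets of $\delta_n$ for some $n$. So $q_x$ and $q_{x'}$ are separated below $\delta$. In $W[J]$, extend each $q_x$ to decide the node of $\dot b$ on level $\delta$. This injects $\mathcal P(\ell)^W$ into that level. But $\mathcal P(\ell)^W$ is uncountable in $W[J]$, and the levels of $K$ are countable. This is a contradiction. ∎
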